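\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\Z}{\mathbf Z}
\newcommand{\A}{\mathscr A}\newcommand{\B}{\mathscr B}\newcommand{\C}{\mathscr C}
\newcommand{\D}{\mathscr D}\newcommand{\E}{\mathscr E}\newcommand{\G}{\mathscr G}
\newcommand{\HH}{\mathscr H}\newcommand{\N}{\mathscr N}\newcommand{\R}{\mathscr R}
\newcommand{\cS}{\mathscr S}\newcommand{\T}{\mathscr T}\newcommand{\W}{\mathscr W}
\newcommand{\K}{\underline K}\newcommand{\Nil}{\underline Nil}\newcommand{\Wh}{\underline Wh}
\newcommand{\e}{\varepsilon}\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\fib}{fib}\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\sect}[1]{\par\vskip 24pt\noindent{\bf #1}\par\nobreak\vskip 12pt}
\newcommand{\sub}[1]{\par\vskip 12pt\noindent{\bf #1}\par\nobreak\vskip 6pt}
\newcommand{\stmt}[2]{\par\vskip 12pt\noindent{\bf #1} {\sl #2}\par\vskip 12pt}
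\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\cqfd}{\hfill$\square$\par\vskip 12pt}
\begin{document}

\centerline{\bf Vanishing of the functors Nil without coherence.}
\vskip 36pt
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\bf Abstract.} We determine the range in which the Waldhausen Nil groups of a ring of finite homological dimension vanish, with no coherence assumption. Vogel's vanishing conjecture turns out to be true in global dimension 2 and false in global dimension 3. For group rings with regular noetherian coefficients we prove it in all degrees. In particular $\Z[G]$ is K-regular if $G$ has finite cohomological dimension, and every group built from the trivial group by amalgamated free products, HNN extensions and directed unions has trivial Whitehead groups.
\vskip 12pt
\noindent{\bf Keywords:} Nil groups, regular rings, t-structures, Whitehead groups.

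\noindent{\bf Mathematics Subject Classification (2020):} 19D35, 19D50, 16E10, 19B28.

\sect{Introduction.}

Let $(A,S)$ be a left-flat bimodule, that is, a ring $A$ with an $A$-bimodule $S$ which is flat on the left. Extending work of Waldhausen [Wa], Vogel [V1] attaches to it a spectrum $\Nil(A,S)$, with homotopy groups $Nil_i(A,S)$. Its connective part is the reduced K-theory of the category of nilpotent maps $P\to P\otimes_AS$, with $P$ finitely generated projective. By theorems 1, 2 and 3 of [V1], the tensor algebra $A\langle S\rangle$ satisfies
$$\K(A\langle S\rangle)\simeq\K(A)\oplus\Sigma\Nil(A,S),$$
and the K-theory of a generalized free product or Laurent extension over a ring $C$, along pure left-flat embeddings, is the sum of a Mayer--Vietoris term and a spectrum $\Sigma\Nil(C\times C,S)$. To use these theorems one has to know when Nil vanishes.

If $A$ is regular coherent, $Nil_i(A,S)$ is zero for $i\geq0$ ([Wa], [V1]) and for $i=-1$ ([BL], [E]). The last assertion of theorem 1 of [V1] is that it is zero for all $i$. For non-coherent rings Vogel proposed the following notion. A class of right $A$-modules is {\sl exact} if it is stable under filtered colimits and contains the third term of any short exact sequence of which it contains two. The ring $A$ is {\sl regular} if the only exact class containing $A$ is the class of all modules. By Lazard's theorem, rings of finite weak dimension are regular. Vogel conjectured in 1990 that $Nil_i(A,S)=0$ for $A$ regular and $i\geq0$ (see [Bi]), and a proof, in all degrees, is announced in [V2].

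We shall see that the correct statement is a vanishing range. Let $\delta(A)\in\{0,1,\dots,\infty\}$ be the least $d$ such that every map from a perfect complex to a module, in the derived category of $A$, factors through a perfect complex with homology in degrees $0,\dots,d$. Then $\delta(A)=0$ if and only if $A$ is regular coherent. Moreover $\delta(A)\leq d$ if $A$ has weak dimension $\leq d$ or global dimension $\leq d+1$ (lemma 2.5).

\stmt{Theorem 1.}{Let $(A,S)$ be a left-flat bimodule with $\delta(A)\leq d$. Then
$$Nil_i(A,S)=0\quad\hbox{for all } i\geq d-1.$$
Hence $K_i(A)\to K_i(A\langle S\rangle)$ is bijective for $i\geq d$, and the K-groups of the generalized free products and Laurent extensions over $A$ considered above agree with their Mayer--Vietoris terms in degrees $\geq d$.}

In particular the conjecture holds in global dimension $\leq2$ and in weak dimension $\leq1$. The range is optimal for every $d$:

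\stmt{Theorem 2.}{For every $d\geq0$ there is a left-flat bimodule $(A,S)$ with $\delta(A)=d$ and $Nil_{d-2}(A,S)\neq0$. For $d\geq2$ one can take $S=A$, with $A$ of weak dimension $d$ and global dimension $d+1$.}

For $d=2$ we get a ring of global dimension 3 with $K_1(A[t])\neq K_1(A)$. This disproves the conjecture, theorem 2 of [V2], and (taking $G=\Z$) theorem 3 of [V2]. The construction, in 5.1--5.3, is elementary and can be read first. The case $d=0$ shows that the last assertion of theorem 1 of [V1] fails in degree $-2$. Its proof uses that $A[t]$ is regular coherent whenever $A$ is, which is not always so ([G], 7.3.13). We use neither that assertion nor any result of [V2].

Vanishing in all degrees requires a regularity condition on bimodules. Let $\N(A)$ be the smallest class of left-flat $A$-bimodules such that:

$\bullet$ it contains $E\otimes_RF$ whenever $R$ is a regular noetherian ring, $E$ is an $(A,R)$-bimodule, $F$ is an $(R,A)$-bimodule and both are flat on the left;

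$\bullet$ it is stable under filtered colimits;

$\bullet$ if it contains two terms of a short exact sequence of left-flat bimodules, it contains the third.

\stmt{Theorem 3.}{Let $0\to S'\to S\to S''\to0$ be an exact sequence of left-flat $A$-bimodules with $S''\in\N(A)$. Then $\Nil(A,S')\to\Nil(A,S)$ is a homotopy equivalence.

If $A\in\N(A)$, then $\Nil(A,S)$ is contractible for every left-flat $S$. This is the case if $A$ is an algebra over a field $k$ and has finite flat dimension over $A^{op}\otimes_kA$.}

The first part should be compared with theorem 6 of [V1], which deals with split sequences and bimodules flat on both sides. The same method proves the conjecture for group rings:

\stmt{Theorem 4.}{Let $k$ be a commutative ring of finite weak dimension, $R$ a regular noetherian $k$-algebra and $G$ a group such that $k[G]$ is regular. Then $\Nil(R[G],S)$ is contractible for every left-flat $S$, and $\K(R[G])\simeq\K(R[G][t_1,\dots,t_m])$ for all $m$.}

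With $k=\Z$ this covers all groups of finite homological dimension and all torsion free groups in Kropholler's class $\mathbf{LH}\mathfrak F$ [Kr], for instance torsion free linear or soluble groups. With $k=\mathbf Q$ it covers the whole of $\mathbf{LH}\mathfrak F$. Denote by $\Wh^R(G)$ the cofiber of the assembly map $BG_+\wedge\K(R)\to\K(R[G])$.

\stmt{Theorem 5.}{Let $R$ be a regular noetherian ring and $H$ a group such that $\Z[H]$ is regular. For any amalgamated free product $G=G_1*_HG_2$, respectively any HNN extension $G$ of a group $G_1$ over $H$, there is a Mayer--Vietoris fibration
$$\Wh^R(H)\to\Wh^R(G_1)\oplus\Wh^R(G_2)\to\Wh^R(G),$$
respectively $\Wh^R(H)\to\Wh^R(G_1)\to\Wh^R(G)$.

Moreover $\Wh^R(G)$ is contractible for every $G$ in the smallest class of groups which contains the trivial group and is stable under directed unions and under amalgamated free products and HNN extensions over arbitrary subgroups.}

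This removes the coherence conditions from Waldhausen's class Cl and from the class Cl$_1$ of [V1]. Theorems 4 and 5 establish, for noetherian coefficients, the conclusions about groups that [V2] aims at. For homotopy K-theory, where no Nil terms occur, the analogue of theorem 5 is due to Bartels and L\"uck [BaL].

The closest earlier result is Efimov's refined theorem of the heart [E], which treats the coherent case in a categorical setting and is shown there to be sharp. That paper also asks for a non-coherent version. Proposition 2.3 gives one for compactly generated categories, under a hypothesis somewhat stronger than the one suggested there. The formal tools of section 1 are not new: the transfer of t-structures is that of Burklund and Levy [BL], the localization sequence is that of Land and Tamme [LT], and the tower of deformed tensor algebras is Efimov's. We prove them in the form we need.

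Section 1 sets up these tools. Theorem 1 is proven in section 2 and theorem 3 in section 3. Section 4 deals with groups and contains the proofs of theorems 4 and 5. The examples of theorem 2 are constructed in section 5.

\sect{1. The categories $\C_\e$ and $\C^\e$ and their properties.}

The following conventions are in force.

$\bullet$ Modules are right modules, and conditions on rings refer to the right side. Regular coherent means that every finitely presented module has a finite resolution by finitely generated projective modules. The derived $\infty$-category of a ring or ring spectrum $B$ is $D(B)$. Grading is homological, and tensor products of complexes are derived.

$\bullet$ In sections 1 to 3, $\B,\C,\D,\dots$ are presentable stable $\infty$-categories [Lu], and functors between them preserve colimits (truncations excepted). Mapping spectra are denoted by $\hom$, and $Y/X$ is the cofiber of a map $X\to Y$.

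$\bullet$ If $\C$ is compactly generated, $\K(\C)$ is the non-connective K-theory of its subcategory $\C^\omega$ of compact objects. If $F$ preserves compact objects, $\K(F)$ is the {\sl cofiber} of the map it induces. For an algebra $A\to B$ we write $\K(B,A)$ for the cofiber of $\K(A)\to\K(B)$.
\vskip 6pt
We use three facts about K-theory.

(K1) K-theory commutes with filtered colimits and is invariant under idempotent completion. If $\C$ is compactly generated, $\C'\subset\C$ is a localizing subcategory generated by compact objects of $\C$, and $\C''$ is its right orthogonal, then $\K(\C')\to\K(\C)\to\K(\C'')$ is a fibration ([N], [BGT]).

(K2) For any ring spectrum $B$, $\Sigma\K(B)$ is naturally a retract of $\K(B[t^{\pm1}])$ [S].

(K3) For any complex $S$ of $A$-bimodules, the tensor algebra and the trivial square zero extension are related by a natural equivalence $\K(A\langle S\rangle,A)\simeq\Sigma\K(A\oplus\Sigma^{-1}S,A)$ [LT].

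By (K3) and the decomposition of [V1] recalled in the introduction, we have
$$\Nil(A,S)\simeq\K(A\oplus\Sigma^{-1}S,A)$$
for left-flat $S$. We take this as a definition if $S$ is a complex. By (K2), $Nil_{i-1}(A,S)$ is a retract of $Nil_i(A[t^{\pm1}],S[t^{\pm1}])$.

\stmt{1.1 Definition:}{A t-category is a compactly generated category $\C$ with a t-structure such that $\C_{\geq0}$ is generated by compact objects under colimits and extensions, and every compact object is bounded. A functor $\Phi:\C\to\C'$ between t-categories has amplitude $\leq a$ if $\Phi(\C_{\leq0})\subset\C'_{\leq a}$.}

We write $X\geq a$, $X\leq b$ and $X\in[a,b]$ in the obvious sense. In a t-category, $\C_{\leq0}$ is stable under filtered colimits, so the homotopy objects $\pi_i$ commute with them. We also recall a standard property of compactly generated t-structures: if a set of compact objects generates $\C_{\geq0}$, every $X\geq0$ is a filtered colimit of objects in the closure of this set under finite colimits and extensions.

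For a ring $A$, $D(A)$ is a t-category. The amplitude of a complex of bimodules $S$ is that of $-\otimes_AS$. A left-flat bimodule has amplitude $\leq0$.

\stmt{1.2 Definition:}{Let $\C$ be compactly generated. An extension of $\C$ is a functor $F:\C\to\D$ whose right adjoint $\widehat F$ is conservative and preserves colimits. We set $M_F=\cof(\id\to\widehat FF)$. If $\C$ is a t-category and $n\geq1$, $F$ is an $n$-extension if $M_F$ has amplitude $\leq-n$.}

For any extension, $F(\C^\omega)$ consists of compact objects and generates $\D$. If $S$ has amplitude $\leq0$, then $D(A)\to D(A\oplus\Sigma^{-1}S)$ is a $1$-extension.

\stmt{1.3 Lemma:}{Let $F:\C\to\D$ be a $1$-extension. Then $\D$ is a t-category with $\D_{\leq0}=\widehat F^{-1}(\C_{\leq0})$, and $F$ is t-exact. On hearts, $F$ is fully faithful and its image is stable under quotients.}

\pf Take the t-structure generated by the objects $FX$ with $X\geq0$ compact ([Lu], 1.4.4.11). The description of $\D_{\leq0}$ follows by adjunction, and $F(\C_{\geq0})\subset\D_{\geq0}$. If $X\leq0$, the sequence $X\to\widehat FFX\to M_FX$ shows that $FX\leq0$. So $F$ is t-exact, and the objects of $\D^\omega$, the thick closure of $F(\C^\omega)$, are bounded.

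On hearts, $F$ has the left exact right adjoint $\pi_0\widehat F$, and the unit is invertible because $M_F$ has amplitude $\leq-1$. If $N$ is in the heart and $\pi_0\widehat FN=0$, then $N\leq-1$, so $N=0$. Applying this to the kernel of the counit $F\pi_0\widehat FN\to N$, we see that the counit is always a monomorphism. If $N$ is a quotient of some $FX$, it is also an epimorphism.\cqfd

\sub{1.4 The categories $\C_\e$ and $\C^\e$.}

Let $\C$ be compactly generated, $I$ an endofunctor of $\C$ and $\e:I\to\id$ a natural transformation. Set $T=\cof(\e)$ and $M=\Sigma I$. We have a cofiber sequence $\id\stackrel\eta\to T\to M$.

Let $\E$ be the category of triples $E=(X,Y,\varphi)$ with $X,Y\in\C$ and $\varphi:X\to TY$. Its colimits are computed on $X$ and $Y$, and
$$\hom(E,E')=\hom(X,X')\times_{\hom(X,TY')}\hom(Y,Y').$$
Thus $\E$ is compactly generated, and $E$ is compact exactly when $X$ and $Y$ are. Define $j,\Delta:\C\to\E$ by $jY=(0,Y,0)$ and $\Delta X=(X,X,\eta)$. Their right adjoints are $E\mapsto Y$ and
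$$\rho E=X\times_{TY}Y=\fib(X\to MY).$$

Let $\C^\e\subset\E$ be the localizing subcategory generated by the image of $\Delta$. Let $\C_\e=\ker\rho$ be its right orthogonal, and $L:\E\to\C_\e$ the localization. Set $u=Lj$. Its right adjoint is the functor $v:\C_\e\to\C$, $E\mapsto Y$.

An object of $\C_\e$ is an object $Y$ with a section of $TY\to MY$, or equivalently with a nullhomotopy of $\e_Y$. The same holds in families: a functor to $\C_\e$ is a functor $f$ to $\C$ together with a nullhomotopy of $\e f:If\to f$.

\stmt{1.5 Lemma:}{(a) $\Delta:\C\to\C^\e$ is an extension with $M_\Delta\simeq I$. It has a retraction preserving compact objects.

(b) $u:\C\to\C_\e$ is an extension, and $vu$ is the colimit of a sequence $\id=U_0\to U_1\to\cdots$ with $U_k/U_{k-1}\simeq M^k$.

(c) There is a cofiber sequence $uMv\to uv\to\id$ of endofunctors of $\C_\e$.

(d) $\K(u)\simeq\Sigma\K(\Delta)$.}

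\pf (a) The unit is the diagonal $X\to X\times_{TX}X$, whose cofiber is $IX$. Either projection is a retraction.

(b) The functor $v$ preserves colimits, and it is conservative since $X\simeq MY$ on $\C_\e$. Set $E_0=jY$ and $E_{k+1}=\cof(\Delta\rho E_k\to E_k)$. The map $\rho\Delta\rho E_k\to\rho E_k$ has the unit as a section, so its fiber is $I\rho E_k$. Hence $\rho E_k\to\rho E_{k+1}$ is null and $\rho E_{k+1}\simeq M\rho E_k$. It follows that $\colim E_k$ lies in $\C_\e$, and so it is $uY$. Let $U_kY$ be the second component of $E_k$. As $\rho E_0=IY$, we get $U_{k+1}Y/U_kY\simeq\Sigma\rho E_k\simeq M^{k+1}Y$.

(c) Apply $L$ to the cofiber sequences $jY\to E\to(X,0,0)$ and $jX\to\Delta X\to(X,0,0)$. This gives a natural cofiber sequence $uX\to uY\to LE$, and $X\simeq MY$ for $E\in\C_\e$.

(d) By additivity the two projections give $\K(\E)\simeq\K(\C)\oplus\K(\C)$. Hence $(\Delta,j):\K(\C)\oplus\K(\C)\to\K(\E)$ is an equivalence too. Now use the fibration $\K(\C^\e)\to\K(\E)\to\K(\C_\e)$.\cqfd

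\stmt{1.6 Lemma:}{Let $F:\C\to\D$ be an extension and $\e:I\to\id$ the fiber of its unit. Then $F\simeq F_1u$, where $F_1:\C_\e\to\D$ is an extension with $vM_{F_1}\simeq\Sigma M_F^2v$.

Repeating this construction gives functors $u_i:\C_i\to\C_{i+1}$ and $F_i:\C_i\to\D$, with $F_0=F$, and we have $\K(\D)\simeq\colim\K(\C_i)$. If $F$ is an $n$-extension, all $u_i$ and $F_i$ are $n$-extensions.}

\pf Here $T=\widehat FF$ and $M=M_F$. For $E=(X,Y,\varphi)$ let $cE$ be the cofiber of the map $FX\to FY$ adjoint to $\varphi$. Since $c\Delta=0$, we have $c\simeq F_1L$, where $F_1$ is the restriction of $c$. Moreover $F_1u\simeq cj=F$. Then $v\widehat F_1\simeq\widehat F$, so $F_1$ is an extension.

For any $E\in\E$ set
$$N(E)=\cof(Y\to\widehat FcE)\simeq\cof(TX\to MY).$$
If $E=jY$, the natural map $MY\to N(E)$ is an equivalence. If $E\in\C_\e$, then $N(E)=vM_{F_1}E$ and the composite $X\to TX\to MY$ is an equivalence. In this case, therefore, the natural map $MY\to N(E)$ is null and $N(E)\simeq\Sigma MX\simeq\Sigma M^2Y$. This proves the formula for $vM_{F_1}$.

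By naturality, $N(jY)\to N(uY)$ is null. So the map from the cofiber of $\hom(X,Y)\to\hom(FX,FY)$ to the cofiber of $\hom(uX,uY)\to\hom(FX,FY)$ is null. This holds at each stage, and thus $\colim\C_i^\omega\to\D^\omega$ is fully faithful. Its image generates $\D$, and (K1) applies.

Finally let $F$ be an $n$-extension. Then so is $u$, by 1.5(b). The functor $M_{F_1}$ has amplitude $\leq1-2n\leq-n$, by the formula above and lemma 1.3.\cqfd

\sect{2. Algebraic K-theory of $n$-extensions.}

Without coherence, compact objects are not stable under truncation. The following condition is a substitute.

\stmt{2.1 Definition:}{A t-category has width $\leq d$ if every compact $X\geq0$ admits a map $X\to W$ with fiber $\geq1$ and with $W\in[0,d]$ compact.}

\stmt{2.2 Lemma:}{Let $\C$ have width $\leq d$ and let $F:\C\to\D$ be a $1$-extension. Let $\W\subset\D$ be the closure under extensions of the objects $FW$ with $W\in[0,d]$ compact. Then every compact $Y\geq0$ in $\D$ admits a map to an object of $\W$ with fiber $\geq1$. In particular $\D$ has width $\leq d$.}

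\pf The object $Y$ is a retract of an iterated extension $V$ of objects $FX_1,\dots,FX_\ell$, with $X_i\geq0$ compact. We prove the conclusion, by induction on $\ell\geq1$, for every compact $Y\geq0$ which receives from such a $V$ a map that is epic on $\pi_0$.

Suppose $V=FX$. By lemma 1.3, $\pi_0Y=FH$ for a quotient $H$ of $\pi_0X$. Write the fiber of $X\to H$ as a filtered colimit of compact objects $Z_i\geq0$. Then $FH=\colim F(X/Z_i)$. Since $Y$ and $FX$ are compact, for some $X'=X/Z_i$ the map $Y\to FH$ lifts to a map $g:Y\to FX'$ whose composite with $FX\to Y$ is the projection. Then $\pi_0g$ is monic and epic. So $Q=\cof(g)$ is compact and $\geq1$.

Write $\tau_{\geq1}X'$ as a filtered colimit of compact objects $Z'_k\geq1$, and let $Q_k$ be the cofiber of $Y\to F(X'/Z'_k)$. We have $Q_k\geq1$, the maps $\pi_1Q\to\pi_1Q_k$ are epic, and $\colim Q_k=\cof(Y\to\pi_0Y)\geq2$. By compactness, $Q\to\Sigma\pi_1Q_k$ is null for some $k$, which forces $\pi_1Q_k=0$. Thus $Y\to F(X'/Z'_k)$ has fiber $\geq1$. It remains to apply 2.1 to $X'/Z'_k$.

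In general, take a cofiber sequence $V'\to V\to FX$ with $V'$ of length $\ell-1$. The first case gives a map $Y/V'\to W''\in\W$ with fiber $Z\geq1$. The fiber $Y'$ of $Y\to W''$ lies in a cofiber sequence $V'\to Y'\to Z$. By induction there is a map $Y'\to W'\in\W$ with fiber $Z'\geq1$. Then $Y/Z'$ is an extension of $W''$ by $W'$, and $Y\to Y/Z'$ is the desired map.\cqfd

\stmt{2.3 Proposition:}{Let $\C$ be a t-category of width $\leq d$, with $d\geq2$, and let $F:\C\to\D$ be an $n$-extension. Then $\pi_i\K(F)=0$ for all $i\geq\max(1,d-n)$. If $F$ has a retraction preserving compact objects, this holds for all $i\geq\max(0,d-n)$.}

\pf We use induction on $i$, for all $\C$, $F$ and $n$ at once.

Let $i=0$. Then $n\geq d$ and $F$ has a retraction $r$, so we have to show that $K_0(\C)\to K_0(\D)$ is surjective. Let $Y\in[a,b]$ be compact in $\D$. If $b-a\geq d-1$, lemma 2.2 gives a map $Y\to\Sigma^aW$, with $W\in\W$, whose fiber lies in $[a+1,b]$. The class of $W$ comes from $K_0(\C)$. Repeating this and shifting, we may suppose that $Y\in[0,d-2]$.

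Set $X=\tau_{\geq0}\widehat FY$ and $Q=\cof(FX\to Y)$. Then $Q\geq0$, and there is a cofiber sequence
$$M_FX\to\tau_{\leq-1}\widehat FY\to\widehat FQ.$$
Since $X\leq d-2\leq n-2$, we have $M_FX\leq-2$. Hence $Q\leq-1$, so $Q=0$. Therefore $Y\simeq FX$, and $X\simeq rY$ is compact.

Let $i\geq1$, and consider the tower of lemma 1.6. By lemma 2.2 each $\C_k$ has width $\leq d$. By lemma 1.5, $\K(u_k)\simeq\Sigma\K(\Delta_k)$, where $\Delta_k$ is an $(n+1)$-extension of $\C_k$ with a retraction. Since $i-1\geq\max(0,d-n-1)$, the induction hypothesis gives $\pi_i\K(u_k)=0$. As $\K(F)$ is a sequential colimit of iterated extensions of the spectra $\K(u_k)$, we get $\pi_i\K(F)=0$.\cqfd

We now turn to rings.

\stmt{2.4 Lemma:}{Let $\cS$ be a stable subcategory of $\C$ and $\T\subset\cS$ a class stable under extensions. Then the class of objects $Y\in\C$ such that every map from an object of $\cS$ to $Y$ factors through an object of $\T$ is stable under extensions.}

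\pf Let $Y'\to Y\to Y''$ be a cofiber sequence with $Y'$ and $Y''$ in the class, and let $Z\to Y$ be a map with $Z\in\cS$. Factor $Z\to Y''$ through $T''\in\T$ and set $Z'=\fib(Z\to T'')$. Factor the induced map $Z'\to Y'$ through $T'\in\T$. Then $Z\to Y$ factors through the pushout of $Z\leftarrow Z'\to T'$, which is an extension of $T''$ by $T'$.\cqfd

\stmt{2.5 Lemma:}{Let $A$ be a ring.

(a) $\delta(A)=0$ if and only if $A$ is regular coherent.

(b) If $A$ has weak dimension $\leq d$ or global dimension $\leq d+1$, then $\delta(A)\leq d$.

(c) $\delta(A[t^{\pm1}])\leq\delta(A)+1$.

(d) If $\delta(A)\leq d$ and $d\geq2$, then $D(A)$ has width $\leq d$.}

\pf Every object of $D(A)$ is the filtered colimit of the perfect complexes mapping to it. So $\delta(A)\leq d$ holds if and only if every module is a filtered colimit of perfect complexes in $[0,d]$.

(a) Every module is a filtered colimit of finitely presented ones, which gives one direction. Conversely, let $H=H_0X$, where $X$ is a finite presentation. If $X\to H$ factors through a perfect complex $W\in[0,0]$, then $H$ is a retract of $W$ and so is perfect.

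(b) A module with a flat resolution $F_*$ of length $d$ is an iterated extension of the $\Sigma^iF_i$. Lazard's theorem and lemma 2.4 give the first case. In the second case every module has a free resolution of length $d+1$. It is the union of its finite based subcomplexes, and these have no homology in degree $d+1$.

(c) An $A[t^{\pm1}]$-module $N$ is the cofiber of an endomorphism of $N\otimes_AA[t^{\pm1}]$. The latter is a filtered colimit of perfect complexes in $[0,\delta(A)]$. Apply lemma 2.4.

(d) Let $X\geq0$ be perfect. Factor $X\to H_0X$ through a perfect $W\in[0,d]$. Then $H_0W=H_0X\oplus H'$ with $H'$ finitely generated. After attaching finitely many $1$-cells to $W$ we may suppose $H'=0$. Now $W/X\geq1$, and $H_1(W/X)$ is a finitely generated quotient of $H_1W$. We kill it by attaching finitely many $2$-cells to $W$. These operations do not change the homology in degrees $\geq3$.\cqfd

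\stmt{2.6 Lemma:}{If $(A,S)$ is a left-flat bimodule and $\delta(A)\leq1$, then $Nil_0(A,S)=0$.}

\pf We write $PS$ for $P\otimes_AS$. Consider the exact category of pairs $(P,f)$, where $P$ is a module which is perfect as a complex and $f:P\to PS$ is nilpotent. By [V1], lemma 1.13, each such pair is a quotient of a pair with finitely generated projective underlying module. By the resolution theorem [Q], it is thus enough to show that $[P,f]=[P,0]$ in the Grothendieck group of this category.

We first claim that any submodule $N\subset P$ is a filtered colimit of perfect modules. Indeed, $P/N$ is the filtered colimit of the perfect complexes $W$ equipped with a factorization $P\to W\to P/N$ of the projection. Each such $W$ maps to one in $[0,1]$. Attaching $1$-cells along finitely many elements of the kernel of $H_0W\to P/N$, we can arrange in addition that $P\to H_0W$ is surjective. These particular $W$ form a cofinal system. The fibers of the corresponding maps $P\to W$ are perfect modules with colimit $N$.

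Suppose $f^n=0$ with $n\geq2$. Since $S$ is flat on the left, there is a finitely generated $N\subset\ker f^{n-1}$ with $f(P)\subset NS$. Write $N=\colim Z_i$ as above. As $P$ is finitely presented, $f$ lifts to $b:P\to Z_iS$ for some $i$. The composite
$$N\subset P\xrightarrow{f^{n-2}}PS^{n-2}\xrightarrow{\ b\ }Z_iS^{n-1}$$
becomes zero in $NS^{n-1}\subset PS^{n-1}$. As $N$ is finitely generated, it is zero after increasing $i$. Set $Z=Z_i$, and let $a:Z\to P$ be the canonical map. Then $f=ab$, and $f'=ba:Z\to ZS$ satisfies $f'^{\,n-1}=bf^{n-2}a=0$.

Equip $P\oplus Z$ with the map $(p,z)\mapsto(0,b(p+az))$. This object is an extension of $(P,0)$ by $(Z,f')$. Through $(p,z)\mapsto p+az$ it is also an extension of $(P,f)$ by $(Z,0)$. So $[P,f]-[P,0]=[Z,f']-[Z,0]$, and we conclude by induction on $n$.\cqfd

\sub{2.7 Proof of theorem 1.}

For $d\geq2$, apply 2.5(d) and proposition 2.3 to the $1$-extension $D(A)\to D(A\oplus\Sigma^{-1}S)$. For $d=1$, the case $d=2$ gives the degrees $i\geq1$ and lemma 2.6 gives $i=0$. For $d=0$, apply the case $d=1$ to $A[t^{\pm1}]$, using 2.5(c) and (K2). The last assertion follows from theorems 1, 2 and 3 of [V1], because $\delta(A\times A)=\delta(A)$.\cqfd

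\sect{3. Negligible functors and the functor $\Nil$.}

We need a vanishing property which is stable under extensions. For this reason we allow all base categories and all transformations $\e$.

\stmt{3.1 Definition:}{A functor $\Phi:\C\to\C'$ between t-categories is K-trivial if it has amplitude $\leq0$ and the following holds. For every t-category $\B$, all functors $P:\B\to\C$ and $Q:\C'\to\B$ of amplitude $\leq0$, and every $\e:\Sigma^{-2}Q\Phi P\to\id$, the functor $u:\B\to\B_\e$ satisfies $\K(u)=0$.

A functor $\Phi$ is negligible if $\Sigma^{-a}\Phi$ is K-trivial for some $a$.}

In this situation $u$ is a $1$-extension by 1.5(b). So $\B_\e$ is a t-category, and $u$ and $v$ have amplitude $\leq0$.

\stmt{3.2 Lemma:}{K-trivial functors are stable under composition on either side with functors of amplitude $\leq0$, under extensions, and under filtered colimits.}

\pf The first assertion is immediate.

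A cofiber sequence $\Phi'\to\Phi\to\Phi''$ gives a cofiber sequence $I'\to I\to I''$, with $I=\Sigma^{-2}Q\Phi P$. Let $\e'$ be the restriction of $\e$ to $I'$, and let $u'$, $v'$ be the adjoint functors between $\B$ and $\B'=\B_{\e'}$. The tautological nullhomotopy of $\e'v'$ makes $\e v'$ descend to a map $I''v'\to v'$. Let
$$\e'':u'I''v'=\Sigma^{-2}(u'Q)\Phi''(Pv')\to\id_{\B'}$$
be its adjoint. A nullhomotopy of a map out of $I$ is the same as a nullhomotopy on $I'$ together with a nullhomotopy of the induced map out of $I''$. By the universal property in 1.4, we get $\B_\e\simeq\B'_{\e''}$, compatibly with the forgetful functors to $\B$. So $u$ is the composite $\B\to\B'\to\B'_{\e''}$. If $\Phi'$ and $\Phi''$ are K-trivial, both factors are equivalences in K-theory.

Suppose $I$ is a filtered colimit of functors $I_\alpha$, and let $\e_\alpha$ be the restrictions of $\e$. The maps $T_\alpha\to T$ give functors $\B^{\e_\alpha}\to\B^\e$ under $\B$. For $X$ compact, $\hom(\Delta X,\Delta Y)=\hom(X,Y\times_{TY}Y)$ commutes with filtered colimits in $T$. So $\K(\Delta)\simeq\colim\K(\Delta_\alpha)$ by (K1), and we conclude by 1.5(d).\cqfd

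\stmt{3.3 Lemma:}{If $F$ is a $1$-extension and $\Sigma M_F$ is K-trivial, then $\K(F)=0$.}

\pf Set $\Phi=\Sigma M_F$ and use lemma 1.6. There $I=\Sigma^{-2}\Phi$, so $\K(u)=0$. Moreover $v\Sigma M_{F_1}\simeq\Phi^2v$, and 1.5(c) gives a cofiber sequence
$$u\Phi^2v\to\Sigma M_{F_1}\to u\Phi^3v.$$
By lemma 3.2, $\Sigma M_{F_1}$ is K-trivial. By induction $\K(u_i)=0$ for all $i$, and hence $\K(F)=0$.\cqfd

\stmt{3.4 Lemma:}{A negligible functor of amplitude $\leq0$ is K-trivial. Negligible functors are stable under shifts, cofibers, composition on either side with functors of finite amplitude, and filtered colimits of uniformly bounded amplitude.}

\pf Suppose $\Phi$ has amplitude $\leq0$ and $\Sigma^{-1}\Phi$ is K-trivial. Given $\e$ as in 3.1, the extension $\Delta:\B\to\B^\e$ has $\Sigma M_\Delta=Q(\Sigma^{-1}\Phi)P$. So $\K(\Delta)=0$ by lemma 3.3, and $\K(u)=0$ by 1.5(d). Thus $\Phi$ is K-trivial. Iterating this proves the first assertion. The others follow from it and lemma 3.2, after a common shift.\cqfd

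\stmt{3.5 Lemma:}{If $R$ is a regular noetherian ring, the identity of $\R=D(R)$ is K-trivial.}

\pf We first check that $\K(F)=0$ for every $1$-extension $F$ of $\R$, a fact due to Burklund and Levy [BL]. By [Lu], 7.1.2.1, $F$ is the base change along a map of ring spectra $R\to B$. The base change along $R[\Z^m]\to B[\Z^m]$ is again a $1$-extension, because $X\otimes_{R[\Z^m]}(B/R)[\Z^m]\simeq X\otimes_RB/R$. As $R[\Z^m]$ is regular noetherian, 2.5 and 2.3 give $\pi_i\K(B[\Z^m],R[\Z^m])=0$ for $i\geq1$. By (K2), $\pi_i\K(F)=0$ for $i\geq1-m$, and $m$ is arbitrary.

Now take $\B$, $P$, $Q$, $\e$ as in 3.1. We absorb $\Sigma^{-2}$ in $P$, so that $\e$ is a map $QP\to\id$ and $PQ$ has amplitude $\leq-2$. The idea is to exchange $QP$ for $PQ$.

Let $\HH$ be the category of triples $(X,Y,a)$ with $X\in\B$, $Y\in\R$ and $a:PX\to Y$. The projections $p_1$, $p_2$ to $\B$ and $\R$ have the left adjoints
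$$l_1X=(X,PX,\id),\qquad l_2Y=(0,Y,0),$$
and $\HH$ is compactly generated. Set $q(X,Y,a)=\cof(a)$. The composite $Q\fib(a)\to QPX\to X$ is adjoint to a map $\theta:\Sigma^{-1}l_1Qq\to\id_\HH$. Let $\G=\HH_\theta$, with its functors $u$ and $v$. Since $ql_1=0$ and $ql_2=\id$, lemma 1.5(b) gives
$$vul_1\simeq l_1,\qquad vul_2/l_2\simeq l_1Q.\eqno(*)$$

By the first formula $ul_1:\B\to\G$ is fully faithful. The right orthogonal of its image consists of the objects with $X=0$. There are no nonzero maps from the image of $l_1$ to such a triple. So by 1.5(c) this right orthogonal is equivalent to $\R$, with localization functor $qv$. By $(*)$ we have $qvul_2\simeq\id$. Hence
$$(ul_1,ul_2):\K(\B)\oplus\K(\R)\to\K(\G)$$
is an equivalence.

Let $\R'\subset\G$ be the localizing subcategory generated by the image of $ul_2$. By $(*)$ the extension $ul_2:\R\to\R'$ has $M=p_2l_1Q=PQ$. By the first paragraph $\K(\R)\simeq\K(\R')$. The right orthogonal of $\R'$ consists of the objects with $Y=0$, that is, of objects $X\in\B$ with a nullhomotopy of $\e_X$. So it is $\B_\e$. The composite $\B\to\G\to\B_\e$ is left adjoint to the forgetful functor, and by (K1) it is an equivalence in K-theory.\cqfd

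A complex of bimodules $S$ will be called negligible if $-\otimes_AS$ is.

\stmt{3.6 Proposition:}{Let $S'\to S\to S''$ be a cofiber sequence of complexes of $A$-bimodules, all of amplitude $\leq0$. If $S''$ is negligible, $\Nil(A,S')\to\Nil(A,S)$ is an equivalence. If the bimodule $A$ is negligible, $\Nil(A,S)$ is contractible for every $S$ of amplitude $\leq0$.}

\pf Let $B'$, $B$, $B''$ be the trivial square zero extensions of $A$ by $\Sigma^{-1}S'$, $\Sigma^{-1}S$, $\Sigma^{-1}S''$. By lemma 1.3, $D(B')$ is a t-category, and the restriction $D(A)\to D(B')$ has amplitude $\leq0$. So has $-\otimes_{B'}A$, because the normalized bar construction over $A$ filters $X\otimes_{B'}A$ with quotients $X\otimes_AS'^{\otimes k}$, $k\geq0$.

Since $B'=B\times_{B''}A$, the $B'$-bimodule $B/B'$ is $\Sigma^{-1}S''$, with both actions through $A$. So for $F:D(B')\to D(B)$, the functor $\Sigma M_F$ is the composite of $-\otimes_{B'}A$, $-\otimes_AS''$ and the restriction. It is K-trivial by 3.4 and 3.2, and lemma 3.3 gives $\K(B')\simeq\K(B)$.

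If $A$ is negligible, so is every $S$ of amplitude $\leq0$, and we take $S'=0$.\cqfd

\sub{3.7 Proof of theorem 3.}

A generator $E\otimes_RF$ of $\N(A)$ defines a composite of two t-exact functors through $D(R)$, so it is negligible by lemma 3.5. By lemma 3.4 all bimodules in $\N(A)$ are negligible, and proposition 3.6 applies.

If $A$ is an algebra over a field $k$, then $A\otimes_kA\in\N(A)$. By Lazard's theorem all flat $A^{op}\otimes_kA$-modules lie in $\N(A)$. The syzygies in a flat bimodule resolution of $A$ are flat on the left. So $A\in\N(A)$ if such a resolution is finite.\cqfd

\sect{4. Group rings and Whitehead spectra.}

\sub{4.1 Proof of theorem 4.}

For a $k[G]$-module $N$, let $\Phi_N$ be the endofunctor $X\mapsto X\otimes_kN$ of $D(R[G])$, where the tensor product is derived and $G$ acts diagonally. Its amplitude is at most the weak dimension of $k$, whatever $N$ is. The correspondence $N\mapsto\Phi_N$ preserves filtered colimits and sends short exact sequences to cofiber sequences. By lemma 3.4, the modules $N$ with $\Phi_N$ negligible form an exact class.

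The functor $\Phi_{k[G]}$ is restriction to $D(R)$ followed by induction. It is negligible by lemma 3.5. As $k[G]$ is regular, $\Phi_k=\id$ is negligible, and proposition 3.6 gives the first assertion. The second follows by taking $S=R[G]$ and replacing $R$ successively by $R[t_1]$, $R[t_1,t_2]$, and so on.\cqfd

The examples listed after theorem 4 come from the following lemma, which is a variant of the stability results in [Bi].

\stmt{4.2 Lemma:}{Let $k$ be a commutative ring of finite weak dimension. The class of groups $G$ with $k[G]$ regular contains the groups of finite homological dimension and the finite groups of order invertible in $k$. It is stable under subgroups and directed unions. It contains $G$ whenever there is a finite dimensional contractible $G$-CW-complex with stabilizers in the class.}

\pf For the first two kinds of groups, $k[G]$ has finite weak dimension.

Denote by $\mathscr V(G)$ the smallest exact class containing $k[G]$. It is stable under sums and summands. For $H\subset G$, induction and restriction are exact and preserve free modules and filtered colimits. So they map $\mathscr V(H)$ to $\mathscr V(G)$ and $\mathscr V(G)$ to $\mathscr V(H)$. Every $k[H]$-module is a summand of a restricted module, which gives stability under subgroups. If $G$ is the directed union of the $G_i$, any $k[G]$-module $N$ is the filtered colimit of the induced modules $N\otimes\Z[G/G_i]$. Finally, if $X$ is a complex as in the statement, $N\otimes C_*(X)$ is a finite resolution of $N$ by sums of modules induced from stabilizers.\cqfd

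\sub{4.3 Proof of theorem 5.}

Set $C=R[H]$. Compare theorems 2 and 3 of [V1] with the Mayer--Vietoris sequence of $BG$, as at the beginning of the proof of [V1], 4.3 and 4.4. This shows that $\Wh^R(G)$ is the sum of the cofiber of the Mayer--Vietoris map and of $\Sigma\Nil(C\times C,S)$, for a left-flat $S$. The identity of $D(C)$ is negligible by 4.1. The identity of $D(C\times C)$ is a sum of two composites of t-exact functors through $D(C)$, so it is negligible too. By proposition 3.6 the Nil term is contractible.

Let $\mathscr X$ be the class of groups $G$ such that $\Z[G]$ is regular and $\Wh^R(G')$ is contractible for all subgroups $G'\subset G$. It contains the trivial group and is stable under subgroups. It is stable under directed unions, because $\Wh^R$ commutes with them. It remains to show that a group $G$ acting without inversion on a tree, with vertex stabilizers in $\mathscr X$, lies in $\mathscr X$.

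By lemma 4.2, $\Z[G]$ is regular. Subgroups of $G$ satisfy the same hypothesis as $G$, so it is enough to show that $\Wh^R(G)$ is contractible. By Bass--Serre theory, $G$ is a directed union of groups obtained from finitely many vertex stabilizers by amalgamated free products and HNN extensions over edge stabilizers. The fibrations just established give the result.\cqfd

\noindent{\bf 4.4 Remark:} The class $\mathscr X$ contains every group of finite cohomological dimension which satisfies the K-theoretic Farrell--Jones conjecture with coefficients. So an amalgam of two such groups over any common subgroup, or the mapping torus of any automorphism of such a group, has trivial Whitehead groups. The Farrell--Jones conjecture predicts that $\Z[G]$ is K-regular for all torsion free $G$. We do not prove this for groups whose group ring is not regular.

\sect{5. Examples.}

Fix a countable field $k$. In 5.1--5.3, categories are ordinary small $k$-linear categories. A {\sl trace} on such a category is a family of linear maps $\tau:\End(X)\to k$ with $\tau(fg)=\tau(gf)$ for all $f:X\to Y$ and $g:Y\to X$. It extends to formal finite direct sums by summing over the diagonal.

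\stmt{5.1 Lemma:}{Let $\A$ be a countable additive category with a trace, and let
$$X_3\xrightarrow{\ \alpha\ }X_2\xrightarrow{\ f\ }X_1\xrightarrow{\ \beta\ }X_0$$
satisfy $f\alpha=0$ and $\beta f=0$. Then $\A$ is a full subcategory of a countable additive category to which the trace extends and in which $f=ba$, with $a\alpha=0$ and $\beta b=0$.}

\pf Define a contravariant functor $N$ and a covariant functor $L$ on $\A$ by
$$N(X)=\Hom(X,X_2)/\alpha\Hom(X,X_3),$$
$$L(Y)=\Hom(X_1,Y)/\Hom(X_0,Y)\beta.$$
The formula $\langle l,n\rangle=lfn$ gives a well defined natural pairing $L(Y)\otimes_kN(X)\to\Hom(X,Y)$. Adjoin to $\A$ an object $Z$ with
$$\Hom(X,Z)=N(X),\quad\Hom(Z,Y)=L(Y),\quad\End(Z)=k\,1_Z\oplus(N\otimes_\A L).$$
Morphisms of $\A$ act on $N$ and $L$ by functoriality. The other compositions are
$$l\circ n=\langle l,n\rangle,\qquad n\circ l=n\otimes l,\qquad(n\otimes l)\circ n'=n\langle l,n'\rangle,$$
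$$l'\circ(n\otimes l)=\langle l',n\rangle l,\qquad(n\otimes l)\circ(n'\otimes l')=n\langle l,n'\rangle\otimes l'.$$
Associativity follows from the naturality of the pairing.

Set $\tau(1_Z)=0$ and $\tau(n\otimes l)=\tau\langle l,n\rangle$. This is well defined, because $\tau\langle l,ng\rangle=\tau\langle gl,n\rangle$ for $g$ in $\A$. The trace identity holds for a pair $(n,l)$ by definition. For a pair $(n\otimes l,n'\otimes l')$, both sides are equal to $\tau(\langle l',n\rangle\langle l,n'\rangle)$.

Let $a\in N(X_2)$ and $b\in L(X_1)$ be the classes of the identities. Then $ba=f$, $a\alpha=0$ and $\beta b=0$. Finally adjoin finite direct sums.\cqfd

\sub{5.2 The ring of an additive category.}

For an additive category $\A$, let $\Lambda=\Lambda(\A)$ be the $k$-algebra obtained by adjoining a unit to $\bigoplus_{X,Y}\Hom(X,Y)$. Each object $X$ gives an idempotent $e_X$. The functor $X\mapsto e_X\Lambda=\bigoplus_Y\Hom(Y,X)$ embeds $\A$ fully faithfully in the category of finitely generated projective $\Lambda$-modules.

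Any finite matrix over $\Lambda$ has its entries in $k(1-e)\oplus e\Lambda e$, for some finite sum $e$ of distinct idempotents $e_X$. So a map of finitely generated free modules is the direct sum of a scalar matrix acting on copies of $(1-e)\Lambda$ and of a map coming from $\A$. Its kernel is therefore the sum of a finitely generated projective module and a module
$$\ker(\beta:e_{X_1}\Lambda\to e_{X_0}\Lambda),\qquad\beta\hbox{ a morphism of }\A.$$
In particular $\Lambda(\A)$ is regular coherent if $\A$ has kernels, as in Auslander's theory of coherent functors.

\stmt{5.3 Proposition:}{There is a countable $k$-algebra $A$ of weak dimension $\leq2$ and global dimension $\leq3$, with a trace $\tau:A\to k$ and an element $x$ such that $x^2=0$ and $\tau(x)=1$. For this ring, $Nil_0(A,A)\neq0$.}

\pf Start with the category of free modules of finite rank over $k[x]/(x^2)$, with the trace given by $\tau(1)=0$ and $\tau(x)=1$. Apply lemma 5.1 successively to each of its countably many triples $(\alpha,f,\beta)$, and take the union. Repeat this countably many times. We get a countable additive category $\A$ with a trace, in which every such triple admits a factorization as in 5.1. Set $A=\Lambda(\A)$. Extend $\tau$ by zero on the new unit and on $\Hom(X,Y)$ for $X\neq Y$.

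Let $J=\ker(\beta)$ be as in 5.2, and consider a relation $\sum f_i\lambda_i=0$ with $f_i\in J$ and $\lambda_i\in A$. Choose a finite sum $e$ of idempotents $e_X$ with $f_ie=f_i$ for all $i$. The row $(f_i)$ and the column $(e\lambda_i)$ define morphisms $f$ and $\alpha$ of $\A$, with $\beta f=0$ and $f\alpha=0$. The factorization $f=ba$ gives $b\in J$ and $a_i\in Ae$ with $f_i=ba_i$ and $\sum a_i\lambda_i=0$. By the equational criterion, $J$ is flat. So every finitely presented module has flat dimension $\leq2$, and $A$ has weak dimension $\leq2$. The global dimension of a countable ring exceeds its weak dimension by at most one [J].

Composing $\tau$ with the Hattori--Stallings trace gives an additive function $(P,f)\mapsto\tau(\mathrm{tr}f)$ on nilpotent endomorphisms. It vanishes on all $(P,0)$ and is $1$ on $(A,x)$. Hence $Nil_0(A,A)\neq0$.\cqfd

Traces of nilpotent elements were used by Lenzing [Le] as an obstruction to finite global dimension for noetherian rings. In the rest of this section $A$, $\tau$ and $x$ are as in 5.3. To get a coherent example we first move the class of $x$ to degree $-2$.

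\stmt{5.4 Lemma:}{$Nil_{-2}(A,\Sigma^{-2}A)\neq0$.}

\pf Set $T_n=A\langle\Sigma^{-n}A\rangle$. This is the graded algebra $A[y]$, with $y$ of degree $-n$ and zero differential.

Let $A'=A[z]/(z^2)$, with $z$ central of degree $0$, and view $A$-modules as $A'$-modules with $z=0$. Let $\T\subset D(A')$ be the thick subcategory generated by $A$. The algebra $\mathrm{Ext}_{k[z]/(z^2)}(k,k)$ is free on one class of homological degree $-1$. So the derived endomorphism ring of $A$ over $A'$ is $T_1$, and $\T\simeq D(T_1)^\omega$.

Let $E$ be the right module $A$, with $z$ acting as left multiplication by $x$. We claim that $E\in\T$. Let $\cS\subset D(A')$ be the stable subcategory of bounded below complexes of finitely generated projective modules. It contains $\T$. It also contains $E$, which has a periodic resolution with differentials $z-x$ and $z+x$. For $Z\in\cS$, the functors $\Hom(Z,\Sigma^i-)$ commute with filtered colimits of modules. So by Lazard's theorem the class of lemma 2.4 contains all shifts of flat $A$-modules. Since $A$ has finite weak dimension, it contains all $A$-modules. It therefore contains $E$, which is an extension of $A/xA$ by $xA$. Thus the identity of $E$ factors through $\T$, which proves the claim.

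The objects of $\T$ are perfect over $A$. Applying $\tau$ to the Lefschetz trace of $z$ gives a homomorphism $K_0(\T)\to k$. It vanishes on the image of $K_0(A)$ and is $1$ on $E$. Hence $\pi_0\K(T_1,A)\neq0$, and by (K3), $\pi_{-1}\K(B,A)\neq0$ for $B=A\oplus\Sigma^{-2}A$.

Now $B=T_2/(y^2)$, so the cofiber of $T_2\to B$ is $\Sigma^{-3}T_2$ as a bimodule. By 2.5 and 2.2, $D(T_2[\Z^2])$ is a t-category of width $\leq4$, and $D(T_2[\Z^2])\to D(B[\Z^2])$ is a $3$-extension. Proposition 2.3 gives $\pi_1\K(B[\Z^2],T_2[\Z^2])=0$. By (K2), $\pi_{-1}\K(B,T_2)=0$. So $\pi_{-1}\K(T_2,A)$ maps onto $\pi_{-1}\K(B,A)$ and is not zero. We conclude by (K3).\cqfd

\stmt{5.5 Proposition:}{There is a left-flat bimodule $(\Gamma,S)$ with $\Gamma$ regular coherent and $Nil_{-2}(\Gamma,S)\neq0$.}

\pf Let $\A'$ be the opposite of a skeleton of the category of finitely presented left $A$-modules. It has kernels, so $\Gamma=\Lambda(\A')$ is regular coherent. The object $A$ gives an idempotent $e$ with $e\Gamma e=A$. For a complex $U$ of $A$-bimodules set
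$$U^\Gamma=\Gamma e\otimes_AU\otimes_Ae\Gamma,$$
with derived tensor products. Since $A$ has weak dimension $\leq2$, the complex $V=(\Sigma^{-2}A)^\Gamma$ has amplitude $\leq0$.

We have $e\Gamma\langle V\rangle e\simeq T_2$. So the localizing subcategories generated by $e\Gamma$ in $D(\Gamma)$ and by $e\Gamma\langle V\rangle$ in $D(\Gamma\langle V\rangle)$ are $D(A)$ and $D(T_2)$. In both cases the right orthogonal consists of the modules $X$ with $Xe=0$. A $\Gamma\langle V\rangle$-module is a $\Gamma$-module $X$ with a map $X\otimes_\Gamma V\to X$, and $Xe=0$ implies $X\otimes_\Gamma V=0$. So restriction identifies the two right orthogonals. By (K1), $\K(\Gamma\langle V\rangle,\Gamma)\simeq\K(T_2,A)$, and lemma 5.4 gives $Nil_{-2}(\Gamma,V)\neq0$.

It remains to replace $V$ by a flat bimodule. Consider the beginning of the bar resolution:
$$0\to\Omega\to A\otimes_kA\otimes_kA\to A\otimes_kA\to A\to0.$$
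It splits as a sequence of left modules. So for any right $A$-module $N$, the complex $N\otimes_A\Omega$ is a second syzygy of $N$, hence a flat module. It follows that $S=\Omega^\Gamma$ defines a t-exact functor, that is, $S$ is an ordinary bimodule which is flat on the left. The sequence above gives a map $V\to S$ whose cofiber is the complex
$$\Gamma e\otimes_kA\otimes_ke\Gamma\to\Gamma e\otimes_ke\Gamma$$
in degrees $0$ and $-1$. This complex has amplitude $\leq0$, and it is negligible by lemma 3.5 applied to $k$. By proposition 3.6, $\Nil(\Gamma,V)\simeq\Nil(\Gamma,S)$.\cqfd

\sub{5.6 Proof of theorem 2.}

For $d=0$ take $(\Gamma,S)$, and for $d=1$ take $(\Gamma[t^{\pm1}],S[t^{\pm1}])$. For $d\geq2$ take $A[\Z^{d-2}]$ as ring and as bimodule. This ring has weak dimension $\leq d$ and global dimension $\leq d+1$. In each case $\delta\leq d$ by lemma 2.5, and $Nil_{d-2}\neq0$ by 5.3, 5.5 and (K2). By theorem 1 and lemma 2.5, all these upper bounds are equalities.\cqfd

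\noindent{\bf 5.7 Remark:} Let $A_\infty$ be the union of the rings $A[\Z^m]$. Each finitely presented $A_\infty$-module is induced from some $A[\Z^m]$ and has finite flat dimension. So $A_\infty$ is regular. Since each $A[\Z^m]$ is a retract of it, $Nil_i(A_\infty,A_\infty)\neq0$ for every $i\geq0$. Thus regularity alone gives no vanishing in any non-negative degree. Proposition 5.5 shows likewise that ``noetherian'' cannot be replaced by ``coherent'' in the definition of $\N(A)$.

\vskip 36pt
\noindent{\bf References:}

\begin{list}{}{\leftmargin 48pt \labelsep 10pt \labelwidth 38pt \itemsep 0pt}
\item[{[BaL]}] A. Bartels and W. L\"uck -- {\sl Isomorphism conjecture for homotopy K-theory and groups acting on trees}, J. Pure Appl. Algebra {\bf 205} (2006), 660--696.
\item[{[Bi]}] F. Bihler -- {\sl Vogel's notion of regularity for non-coherent rings}, arXiv:math/0612569.
\item[{[BGT]}] A. Blumberg, D. Gepner and G. Tabuada -- {\sl A universal characterization of higher algebraic K-theory}, Geom. Topol. {\bf 17} (2013), 733--838.
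\item[{[BL]}] R. Burklund and I. Levy -- {\sl On the K-theory of regular coconnective algebras}, Selecta Math. {\bf 29} (2023), arXiv:2112.14723.
\item[{[E]}] A. I. Efimov -- {\sl Theorem of the heart for Weibel's homotopy K-theory}, arXiv:2603.08653.
\item[{[G]}] S. Glaz -- {\sl Commutative coherent rings}, Lecture Notes in Math. {\bf 1371}, Springer (1989).
\item[{[J]}] C. U. Jensen -- {\sl On homological dimensions of rings with countably generated ideals}, Math. Scand. {\bf 18} (1966), 97--105.
\item[{[Kr]}] P. H. Kropholler -- {\sl On groups of type $(FP)_\infty$}, J. Pure Appl. Algebra {\bf 90} (1993), 55--67.
\item[{[LT]}] M. Land and G. Tamme -- {\sl On the K-theory of pushouts}, arXiv:2304.12812.
\item[{[Le]}] H. Lenzing -- {\sl Nilpotente Elemente in Ringen von endlicher globaler Dimension}, Math. Z. {\bf 108} (1969), 313--324.
\item[{[Lu]}] J. Lurie -- {\sl Higher algebra} (2017).
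\item[{[N]}] A. Neeman -- {\sl The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. {\bf 25} (1992), 547--566.
\item[{[Q]}] D. Quillen -- {\sl Higher algebraic K-theory I}, Lecture Notes in Math. {\bf 341} (1973), 85--147.
\item[{[S]}] V. Saunier -- {\sl The fundamental theorem of localizing invariants}, Ann. K-Theory {\bf 8} (2023), 609--643.
\item[{[V1]}] P. Vogel -- {\sl Algebraic K-theory of generalized free products and functors Nil}, arXiv:1909.02413.
\item[{[V2]}] P. Vogel -- {\sl Regular exact categories and algebraic K-theory}, arXiv:2504.08488.
\item[{[Wa]}] F. Waldhausen -- {\sl Algebraic K-theory of generalized free products}, Annals of Math. {\bf 108} (1978), 135--256.
\end{list}
\end{document}
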